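\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\RCD}{\mathrm{RCD}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{\bf Bi-Lipschitz embeddings of non-collapsed RCD$(K,n)$ spaces into Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
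\maketitle

\begin{abstract}
We prove that every ball in a non-collapsed RCD$(K,n)$ space admits a bi-Lipschitz embedding into $\R^m$. The dimension $m$ depends only on $n$, and the distortion is bounded in terms of $K$, $n$, the radius and a lower volume bound. Nothing is assumed about the singular set. For smooth manifolds this proves a conjecture of Eriksson-Bique, in a stronger form. If $K=0$ and the volume growth is Euclidean, then the whole space embeds. The main new tool is a dimension reduction theorem for doubling subsets of a Hilbert space whose secant directions turn slowly from scale to scale.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Embeddings of Riemannian manifolds}

A map $F$ from a metric space $(X,\sd)$ into a Hilbert space is a \textit{bi-Lipschitz embedding with distortion at most $L$} if, after multiplication by a constant,
\begin{equation}\label{bilip}
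\sd(x,y)\le |F(x)-F(y)|\le L\,\sd(x,y),\quad \forall x,y\in X.
\end{equation}

B\'erard-Besson-Gallot \cite{BBG94} embed a closed Riemannian manifold into a Hilbert space through its heat kernel. Portegies \cite{P16} shows that a controlled number of eigenfunctions already gives an almost isometric embedding, if the Ricci curvature and the injectivity radius are bounded below and the volume is bounded above. The bound on the injectivity radius prevents singularities from forming, and one would like to dispense with it.

Under sectional curvature bounds this has been done. Eriksson-Bique \cite{E18} embeds balls in manifolds with two-sided curvature bounds into Euclidean space, with controlled dimension and distortion. Zolotov \cite{Z19} does the same for Alexandrov spaces. For Ricci curvature, Eriksson-Bique conjectured a positive answer to the first of the following questions \cite[Conjecture 1.11]{E18}.

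\begin{ques}\label{q1}
Let $(M^n,g)$ be complete with $\mathrm{Ric}_g\ge -(n-1)g$. Let $S\subset M^n$ have diameter at most $D$, and assume $\mathrm{vol}_g(B_1(o))>v$ for some $o\in S$. Does $S$ admit a bi-Lipschitz embedding into a Euclidean space, with dimension and distortion bounded in terms of $n$, $D$ and $v$?
\end{ques}

\begin{ques}\label{q2}
Does every compact non-collapsed limit of such manifolds, including its singular points, admit a bi-Lipschitz embedding into a Euclidean space?
\end{ques}

We answer both questions affirmatively, in the non-smooth setting described next.

\subsection{Embeddings of RCD$(K,N)$ spaces}

\subsubsection{Eigenmaps, distance functions and charts}

An RCD$(K,N)$ space is a metric measure space $(X,\sd,\mm)$ with Ricci curvature at least $K$ and dimension at most $N$ in the synthetic sense, whose Sobolev space $H^{1,2}$ is a Hilbert space \cite{AGS14,G15,EKS15}. Following De Philippis-Gigli \cite{DG18}, an RCD$(K,n)$ space is called \textit{non-collapsed} if $\mm$ is the Hausdorff measure $\Hn$. This class contains the manifolds and the limit spaces in Questions \ref{q1} and \ref{q2}.

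The heat kernel embedding is extended to compact RCD spaces by Ambrosio-Honda-Portegies-Tewodrose \cite{AHPT21}. Honda \cite{H21} proves that an isometric immersion by eigenfunctions is locally bi-Lipschitz. However, Huang \cite{Hu22} shows that a compact non-collapsed space carrying such an immersion is a smooth manifold. On a singular space the heat kernel embedding need not be bi-Lipschitz, see \cite{HS21} and Example \ref{ex1}.

Two earlier results deal with the regular part of the space. Colding-Naber \cite{CN13} prove that, on a non-collapsed limit space, distance functions give a bi-Lipschitz map into $L^2$ of each bounded set of points which are uniformly almost Euclidean at all small scales. They pass to a Euclidean target by quoting a projection theorem from \cite{MW05}. This step provides no bound on the dimension or the distortion, and we do not use it. The recent preprint \cite{O26a} proves that every regular point of a non-collapsed RCD$(K,n)$ space has a neighborhood which is bi-Lipschitz to an open subset of $\R^n$. Our proofs do not depend on it.

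\subsubsection{The embedding theorem}

The main result of this paper is the following.

\begin{thm}\label{main}
For every integer $n\ge2$ there exists $m=m(n)$ with the following property. Let $(X,\sd,\Hn)$ be a non-collapsed $\RCD(K,n)$ space, let $o\in X$ satisfy $\Hn(B_1(o))\ge v>0$, and let $D>0$. Then $B_D(o)$, with the distance $\sd$, admits a bi-Lipschitz embedding into $\R^m$ with distortion at most $C(K,n,D,v)$.
\end{thm}

This gives more than Question \ref{q1} asks for, since $m$ is independent of $K$, $D$ and $v$. The next corollary contains the answer to Question \ref{q2}.

\begin{cor}\label{cor}
Let $(X,\sd,\Hn)$ be a non-collapsed $\RCD(K,n)$ space with $n\ge2$.
\begin{enumerate}
\item[$(1)$] If $X$ is compact, then it admits a bi-Lipschitz embedding into $\R^{m(n)}$.
\item[$(2)$] If $K=0$ and $\Hn(B_R(o))\ge vR^n$ for some $o\in X$, some $v>0$ and all $R>0$, then $X$ admits a bi-Lipschitz embedding into $\R^{m(n)}$ with distortion at most $C(n,v)$.
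\end{enumerate}
\end{cor}

\subsection{A dimension reduction theorem}

The main difficulty in Theorem \ref{main} is to obtain a finite dimensional target. Lang-Plaut \cite{LP01} asked whether every doubling subset of a Hilbert space has a bi-Lipschitz embedding into some $\R^m$, and by \cite{O26b} the answer is negative. We prove that such an embedding exists if the secant directions of the set turn slowly. In the statement, $p_k(x)$ controls how much the secants at $x$ turn between the scales $2^{-k}$ and $2^{-k-1}$.

\begin{thm}\label{reduction}
For all $n,A\in\mathbb{N}_+$ there exist $\delta_0>0$, $m$ and $L$, depending only on $n$ and $A$, with the following property. Let $E$ be a finite subset of a Hilbert space with $\diam E\le1$. For each integer $i\ge0$, let $p_i:E\to[0,\infty)$ be a function, and for each $q\in E$ let $W_i(q)$ be a set of at most $A$ unit vectors. Assume the following.
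\begin{enumerate}
\item[$(a)$] For $0<r\le R$, any $r$-separated subset of $E$ lying in a ball of radius $R$ has at most $A(R/r)^n$ points.
\item[$(b)$] $\sum_i p_i\le\delta_0$, and each $p_i$ is $A2^i$-Lipschitz.
\item[$(c)$] Whenever $x,y,q\in E$ and $0\le i\le j$ satisfy
\[
|x-q|\le 2^{1-i},\qquad 2^{-j-1}<|x-y|\le2^{-j},\qquad \sum_{k=i}^jp_k(x)^{1/4}\le \frac1A,
\]
there exists $w\in W_i(q)$ with $|\langle w,x-y\rangle|\ge|x-y|/2$.
\end{enumerate}
Then $E$ admits a bi-Lipschitz embedding into $\R^m$ with distortion at most $L$.
\end{thm}

Note that $\sum_kp_k^{1/4}$ may be arbitrarily large, so the total turning is not bounded. This does occur under a lower Ricci bound: in the examples of \cite{CN13}, the angle between two geodesics issuing from a regular point oscillates between $0$ and $\pi$.

\subsection{Outline of the proofs}

Theorem \ref{reduction} is proved in Section \ref{sec3} by correcting a Lipschitz map again and again, always in the same target. Each correction has two steps. First, optimal transport gives a $1$-Lipschitz map of the target, close to the identity, which flattens the image at a small scale and so frees two coordinates. Then a spiral in these coordinates restores a direction that the map had lost. A correction multiplies the Lipschitz constant by $1+C\eta$ and takes effect $8\log_2(1/\eta)$ dyadic scales later. We choose $\eta$ according to the size of the $p_i$. Then the losses are summable, and the secants hardly turn during the delay.

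Spirals in normal directions go back to Nash \cite{N54}, and normal perturbations are used for a metric embedding problem by Tao \cite{T21}. The flattening step is related in spirit to the perturbations of Lipschitz maps in \cite{B20} and to the use of Monge-Amp\`ere equations in \cite{Sr18}.

In Section \ref{sec4} we consider a set on which the Bishop-Gromov volume ratio is almost constant. The argument of Colding-Naber \cite{CN13} embeds it into $L^2$. We verify condition $(c)$ for the image, with $p_k$ the change of the volume ratio at the $k$-th scale. For this we need a power rate in the principle that volume cones are metric cones \cite{ChCo96,DG16}.

In Section \ref{sec5} these embeddings are glued together. We follow the method of Seo \cite{Se11} and Zolotov \cite{Z19}, which rests on that of Assouad \cite{A83}, and add weights so that all values of the volume ratio share the same coordinates.

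\section{Notation and preliminary results}

We denote by $C$ and $c$ positive constants which may vary from line to line. They depend only on $n$ and $A$ in Section \ref{sec3}, and only on $n$ elsewhere, unless other parameters are displayed.

\subsection{Metric spaces}

Balls $B_r(x)$ are open, and $\Lip(F|S)$ is the Lipschitz constant of $F$ on $S$. A set is $r$\textit{-separated} if its distinct points are at distance at least $r$. If a finite set has at most $M$ points in each ball of radius $R$, then a greedy coloring splits it into $M$ subsets which are $R$-separated. We use this fact freely, as well as the extension theorems of McShane and Kirszbraun. The total variation norm of a measure is written $\|\cdot\|$.

\subsection{First and second order calculus on RCD$(K,N)$ spaces}

Let $(X,\sd,\mm)$ be an RCD$(K,N)$ space with $K\le0$ and $1<N<\infty$, and let $g$ be its canonical Riemannian metric. For $x\in X$ put $b_x:=\sd(x,\cdot)^2/2$. By \cite{GRS16}, $\mm$-a.e. $z$ is joined to $x$ by a unique geodesic. We parametrize it as $t\mapsto\Gamma_x^t(z)$ on $[0,1]$, with $\Gamma_x^0(z)=x$. A \textit{test function} is a bounded Lipschitz function $f\in D(\Delta)$ with $\Delta f\in H^{1,2}\cap L^\infty$. We need the following known facts.

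\begin{enumerate}
\item[(F1)] (Laplacian comparison \cite{G15}) The distributional Laplacian $\mathbf{\Delta}b_x$ is a Radon measure, and $\mathbf{\Delta}b_x\le(N+|K|\sd(x,\cdot)^2)\mm$.

\item[(F2)] (Bochner inequality \cite{S14,G18}) For test functions $f$ and $\varphi\ge0$,
\[
\int\varphi|\Hess f|_{\mathsf{HS}}^2\dd\mm\le\int\Big(\frac12|\nabla f|^2\Delta\varphi-\varphi\langle\nabla\Delta f,\nabla f\rangle+|K|\varphi|\nabla f|^2\Big)\dd\mm.
\]
If $\mm$ is a multiple of $\mathcal{H}^N$, then $\langle\Hess f,g\rangle=\Delta f$ and $|g|_{\mathsf{HS}}^2=N$ \cite{Ha18,DG18}.

\item[(F3)] (Cut-off functions \cite{AMS16,MN19}) If $K\ge-1$, there is a test function $\varphi$ with $0\le\varphi\le1$ and $|\Delta\varphi|\le C(N)$, which equals $1$ on $B_2(x)$ and is supported in $B_4(x)$.

\item[(F4)] (Differentiation along Wasserstein geodesics \cite{G13,GT21}) Let $\mu$ be the normalized restriction of $\mm$ to a bounded Borel set of positive measure. Put $\mu_t=(\Gamma_x^t)_\sharp\mu$ and $I(t)=\int f\dd\mu_t$. If $f$ is locally Lipschitz, then $I\in C^1((0,1])$ and
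\[
tI'(t)=\int\langle\nabla f,\nabla b_x\rangle\dd\mu_t.
\]
If $f$ is a test function, then $I\in C^2((0,1])$ and
\[
t^2I''(t)=\int\Hess f(\nabla b_x,\nabla b_x)\dd\mu_t.
\]
(The cited formulas apply on each $[\epsilon,1]$, where the $\mu_t$ have uniformly bounded densities and supports.)

\item[(F5)] (Products \cite{EKS15,GR22}) $X\times X$ is an RCD$(K,2N)$ space, on which the inner product of two gradients is the sum of the inner products of the partial gradients.
\end{enumerate}

\subsection{The volume ratio}

From now on $(X,\sd,\Hn)$ is a non-collapsed RCD$(-1,n)$ space with $n\ge2$. The measure contraction property \cite{St06,CS12} and the inequality $\coth s-1/s\le s/3$ give
\begin{equation}\label{mcp}
(\Gamma_x^{r/R})_\sharp\big(\Hn\llcorner B_R(x)\big)\le (R/r)^n e^{(R^2-r^2)/6}\,\Hn\llcorner B_r(x),\quad 0<r\le R.
\end{equation}
Comparing total masses gives the Bishop-Gromov inequality. In particular, an $r$-separated subset of a ball of radius $R\in[r,100]$ has at most $C(R/r)^n$ points. Let $\omega_n$ be the volume of the unit ball of $\R^n$, and set
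\[
u(x,r):=\log\frac{\omega_nr^n}{\Hn(B_r(x))}+r^2,\qquad \mu_{x,r}:=\frac{\Hn\llcorner B_r(x)}{\Hn(B_r(x))}.
\]

\begin{lem}\label{volume}
Let $0<r\le R\le1$ and $p:=u(x,R)-u(x,r)$. Then the following hold.
\begin{enumerate}
\item[$(1)$] $u(x,r)\ge0$ and $p\ge\frac56(R^2-r^2)$.
\item[$(2)$] $(\Gamma_x^{r/R})_\sharp\mu_{x,R}\le e^p\mu_{x,r}$ and $\|(\Gamma_x^{r/R})_\sharp\mu_{x,R}-\mu_{x,r}\|\le2p$.
\item[$(3)$] If $\sd(x,y)\le r$, then $|u(x,r)-u(y,r)|+\|\mu_{x,r}-\mu_{y,r}\|\le C\sd(x,y)/r$.
\end{enumerate}
\end{lem}

\begin{proof}
The lower bound on $p$ and the first part of (2) follow from (\ref{mcp}). The Bishop inequality \cite[Corollary 1.7]{DG18} says that $\lim_{r\to0}u(x,r)\ge0$, which completes (1). Two probability measures with $\nu\le e^p\mu$ satisfy $\|\nu-\mu\|\le2(1-e^{-p})$, which completes (2). For (3), put $s=\sd(x,y)$. Then $B_r(y)\subset B_{r+s}(x)$ and $\Hn(B_{r+s}(x))\le(1+Cs/r)\Hn(B_r(x))$, and the same holds with $x$ and $y$ exchanged.
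\end{proof}

\section{Dimension reduction in Hilbert space}\label{sec3}

This section proves Theorem \ref{reduction}. It does not involve curvature.

\subsection{Correcting a Lipschitz map}

We first flatten $\R^m$ near finitely many prescribed points. The essential feature is the small power of $N$ in (\ref{flat}).

\begin{lem}\label{flatten}
Let $m\ge3$, $y_1,\dots,y_N\in\R^m$ and $\eta>0$. There exist a $1$-Lipschitz map $G:\R^m\to\R^m$ and orthogonal projections $P_1,\dots,P_N$ of rank two such that, for every $k$, $|G(y_k)-y_k|\le\eta$ and
\begin{equation}\label{flat}
|P_k(G(y)-G(y_k))|\le C(m)\,\eta^{-1}N^{\frac{2}{m-1}}|y-y_k|^2,\quad\forall y\in\R^m.
\end{equation}
\end{lem}

\begin{proof}
Let $\lambda$ be the normalized Lebesgue measure on the closed ball of radius $\eta$ about the origin. Consider all tuples $(\pi_1,\dots,\pi_N)$ of probability measures with $\frac1N\sum_k\pi_k=\lambda$, and let $\beta_k$ be the barycenter of $\pi_k$. These tuples form a convex, weakly compact set. Choose one which minimizes $\sum_k|y_k-\beta_k|^2$, and put $x_k:=y_k-\beta_k$.

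By the first variation, this tuple maximizes $\sum_k\int\langle x_k,\xi\rangle\dd\pi_k(\xi)$ when the $x_k$ are held fixed. Thus $\frac1N\sum_k\delta_{x_k}\otimes\pi_k$ is an optimal coupling of its marginals for the quadratic cost. By \cite[Theorem 2.12]{V03}, there is a proper lower semicontinuous convex function $\psi$ with $\operatorname{supp}\pi_k\subset\partial\psi(x_k)$ for all $k$. Since $\partial\psi(x_k)$ is closed and convex, it contains $\beta_k$. The proximal map $G:=(\mathrm{id}+\partial\psi)^{-1}$ is defined on $\R^m$ and is $1$-Lipschitz. It satisfies $G(y_k)=x_k$, so $|G(y_k)-y_k|\le\eta$.

Fix $k$ and $y$, and put $e:=G(y)-x_k$. Since $y-G(y)\in\partial\psi(G(y))$, the monotonicity of $\partial\psi$ gives, for $\xi\in\operatorname{supp}\pi_k$,
\[
\langle\xi-\beta_k,e\rangle\le\langle y-G(y)-\beta_k,e\rangle=\langle y-y_k-e,e\rangle\le\tfrac14|y-y_k|^2.
\]
The left side has $\pi_k$-mean zero, so the mean of its absolute value is at most $\frac12|y-y_k|^2$. As $|\xi-\beta_k|\le2\eta$, the covariance matrix $\Sigma_k$ of $\pi_k$ satisfies
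\begin{equation}\label{cov}
|\Sigma_ke|\le\eta|y-y_k|^2.
\end{equation}

Let $s_1\ge s_2\ge\cdots\ge s_m$ be the eigenvalues of $\Sigma_k$, and let $P_k$ project onto the span of the first two vectors of a corresponding orthonormal eigenbasis. By Chebyshev's inequality, at least half of $\pi_k$ lies within distance $\sqrt{2(m-1)s_2}$ of a line. Since $\pi_k\le N\lambda$, we get $1\le C(m)N(\sqrt{s_2}/\eta)^{m-1}$. Now (\ref{flat}) follows from (\ref{cov}) and $s_2|P_ke|\le|\Sigma_ke|$.
\end{proof}

The next lemma makes an arbitrary Lipschitz map detect a given direction $w$ at small scales, at almost no cost. Put $m_0:=4n+1$.

\begin{lem}\label{correct}
There exists $M=M(n,A)$ with the following property. Let $E$ be a finite subset of a ball of radius $6$ in a Hilbert space, satisfying condition $(a)$ of Theorem \ref{reduction}, and let $0<\eta\le1/3$. Then $E$ has a cover $E_1,\dots,E_M$ such that, for every $\nu\le M$, every unit vector $w$ and every $1$-Lipschitz map $F:E\to\R^{m_0}$, there exists $F':E\to\R^{m_0}$ with
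\[
\Lip(F'|E)\le1+C\eta,\qquad |F'-F|\le C\eta,
\]
and
\begin{equation}\label{detect}
|\langle w,x-y\rangle|\le3|F'(x)-F'(y)|+C\eta|x-y|
\end{equation}
for all $x\in E_\nu$ and $y\in E$ with $|x-y|\le\eta^8$.
\end{lem}

\begin{proof}
Split a maximal $\eta^7$-separated subset of $E$ into $10\eta^7$-separated sets $Z_1,\dots,Z_M$. Let $E_\nu$ consist of the points of $E$ at distance less than $\eta^7$ from $Z_\nu$. Fix $\nu$, $w$ and $F$. Let $V$ be the finite dimensional space spanned by $E$ and $w$, and extend $F$ to a $1$-Lipschitz map on $V$.

\textbf{Step 1} Flattening and smoothing.

Let $\rho:=\eta^6$, and let $\{x_1,\dots,x_N\}$ be a maximal $\rho$-separated subset of $E$. Then $N\le C\rho^{-n}$, so $N^{2/(m_0-1)}\le C\rho^{-1/2}$. Lemma \ref{flatten} for the points $F(x_k)$ gives $G$ and $P_k$ with
\begin{equation}\label{flat2}
|P_k(GF(x)-GF(x_k))|\le C\eta^{-1}\rho^{3/2}=C\eta^8\quad\text{if }|x-x_k|\le3\rho.
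\end{equation}
Define on $V$
\[
F_1(x):=\frac1{2\rho}\int_{-\rho}^{\rho}GF(x+tw)\dd t,\qquad
a(x):=\frac{GF(x+\rho w)-GF(x-\rho w)}{2\rho}.
\]
The map $F_1$ is $1$-Lipschitz, and $|F_1-F|\le\eta+3\rho$ on $E$. Its derivative in the direction $w$ is $a$, which is $\rho^{-1}$-Lipschitz and satisfies $|a|\le1$.

Fix $z\in Z_\nu$, choose $k$ with $|z-x_k|\le\rho$, and write $P=P_k$. By (\ref{flat2}), on $B_{3\eta^7}(z)$ we have
\begin{equation}\label{flat3}
|P(F_1-F_1(z))|\le C\eta^8,\qquad |Pa(z)|\le C\eta^2,\qquad |a-a(z)|\le3\eta.
\end{equation}

\textbf{Step 2} The missing coordinate.

Define the $2$-Lipschitz function
\[
h(x):=\langle w,x\rangle-\langle a(z),F_1(x)\rangle.
\]
At a point of $B_{3\eta^7}(z)$ where $F_1$ is differentiable, consider the bilinear form
\[
\mathcal{D}(\xi,\xi'):=\langle\xi,\xi'\rangle-\langle dF_1(\xi),dF_1(\xi')\rangle.
\]
It is positive semidefinite and $\mathcal{D}(w,w)\le1$. For a unit vector $\xi$, (\ref{flat3}) gives $|dh(\xi)-\mathcal{D}(w,\xi)|\le3\eta$. By the Cauchy-Schwarz inequality, $|dh(\xi)|\le\mathcal{D}(\xi,\xi)^{1/2}+3\eta$. Hence
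\begin{equation}\label{slack}
|dF_1(\xi)|^2+|dh(\xi)|^2\le1+C\eta.
\end{equation}

\textbf{Step 3} The spiral.

Identify the range of $P$ with $\mathbb{C}$. Let $\chi:V\to[0,1]$ be $\eta^{-7}$-Lipschitz, equal to $1$ on $B_{2\eta^7}(z)$ and to $0$ outside $B_{3\eta^7}(z)$. On the latter ball set
\[
F':=F_1+\chi\Big(\eta^8\exp\big(\sqrt{-1}\,h/\eta^8\big)-P(F_1-F_1(z))\Big).
\]
These balls are disjoint for different $z\in Z_\nu$. Outside them set $F':=F_1$. Then $F'$ is Lipschitz on $V$, and $|F'-F_1|\le C\eta^8$. By (\ref{flat3}), the term of $dF'(\xi)$ containing $d\chi$ has norm at most $C\eta$. The sum of the other terms has squared norm at most
\[
|(1-P)dF_1(\xi)|^2+\big((1-\chi)|PdF_1(\xi)|+\chi|dh(\xi)|\big)^2\le|dF_1(\xi)|^2+|dh(\xi)|^2.
\]
By (\ref{slack}), $F'$ is $(1+C\eta)$-Lipschitz.

Finally let $|x-z|<\eta^7$ and $|x-y|\le\eta^8$. Then $\chi(x)=\chi(y)=1$ and $|h(x)-h(y)|\le2\eta^8$. Therefore
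\[
|F'(x)-F'(y)|\ge\max\Big\{|(1-P)(F_1(x)-F_1(y))|,\ \tfrac12|h(x)-h(y)|\Big\}.
\]
Since $\langle w,x-y\rangle=h(x)-h(y)+\langle a(z),F_1(x)-F_1(y)\rangle$ and $|Pa(z)|\le C\eta^2$, we obtain (\ref{detect}).
\end{proof}

\subsection{Iterating the corrections}

A correction may destroy the effect of earlier ones before its own effect begins. We therefore run a bounded number of maps in parallel, and leave one of them untouched while another is being corrected.

\begin{proof}[Proof of Theorem \ref{reduction}]
Adding or repeating vectors, we regard each $W_i(q)$ as a list of exactly $A$ vectors. All balls in this proof are intersected with $E$. The constants $C$ do not depend on $\delta_0\le 1/3$.

\textbf{Step 1} The schedule.

Choose $I\ge0$ such that $E$ is $2^{-I}$-separated. For $0\le l\le I$ let $N_l$ be a maximal $2^{-l}$-separated subset of $E$, so that $N_I=E$. A \textit{node of level $l$} is a pair $Q=(q,l)$ with $q\in N_l$. For $l\ge1$, assign to it a parent $(q',l-1)$ with $|q-q'|\le2^{1-l}$. Each $x\in E$ then determines a branch $Q_l=(q_l,l)$, $0\le l\le I$, with $q_I=x$ and $|x-q_l|<2^{1-l}$.

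Put $\tilde p_l:=\sum_{k\le l}2^{k-l}p_k$. Then $\tilde p_l\le\delta_0$ and $\sum_l\tilde p_l\le2\delta_0$. For $Q=(q,l)$ define
\[
\eta(Q):=\min_{B_{25\cdot2^{-l}}(q)}\tilde p_l,\qquad
\tau(Q):=l+\Big\lceil8\log_2\frac1{\eta(Q)}\Big\rceil\in(l,\infty].
\]
Thus $\tau(Q)$ is the level at which a correction made at $Q$ takes effect.

We attach to each node $Q$ a \textit{pending node} $\pi(Q)$ and a \textit{completed node} $\kappa(Q)$. At level $0$, set $\pi(Q)=Q$ and $\kappa(Q)=\emptyset$. If $Q$ has level $l\ge1$ and parent $Q'$, put $P=\pi(Q')$ and
\[
\pi(Q):=\begin{cases}P&\text{if }l<\tau(P)\le\tau(Q),\\Q&\text{otherwise},\end{cases}
\qquad
\kappa(Q):=\begin{cases}P&\text{if }\tau(P)=l,\\\kappa(Q')&\text{otherwise}.\end{cases}
\]
We call $Q$ \textit{active} if $\pi(Q)=Q$, and say that a \textit{completion} occurs at $Q$ if $\tau(P)=l$. All pending and completed nodes are active. By construction,
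\begin{equation}\label{sched}
l<\tau(\pi(Q))\le\tau(Q),
\end{equation}
and $\tau(\pi(Q))\le\tau(\pi(Q'))$ unless a completion occurs at $Q$.

Color the active nodes one at a time, in order of increasing level. Give $Q=(q,l)$ a color different from those already given to $\pi(\hat Q)$ and $\kappa(\hat Q)$, for all nodes $\hat Q=(\hat q,l)$ with $|q-\hat q|\le20\cdot2^{-l}$. By $(a)$, $C$ colors suffice. Distinct active nodes with the same level $l$ and the same color have centers more than $20\cdot2^{-l}$ apart.

\textbf{Step 2} The maps and their Lipschitz constants.

Fix a color, an index $\omega\le A$ and an index $\nu\le M$. We construct maps $F_l:E\to\R^{m_0}$, starting from $F_{-1}=0$. For each active node $Q=(q,l)$ of this color with $\eta(Q)>0$, put
\[
D_Q:=B_{6\cdot2^{-l}}(q),\qquad L_Q:=\max\{1,\Lip(F_{l-1}|D_Q)\}.
\]
These sets are disjoint. Apply Lemma \ref{correct}, rescaled by $2^{-l}$, to $F_{l-1}/L_Q$ on $D_Q$, with $\eta(Q)$, $\nu$ and the $\omega$-th vector of $W_l(q)$. The cover of $D_Q$ is chosen once, independently of $\omega$ and $\nu$. Multiply the resulting map by $L_Q$ and call it $F_Q'$. Let $\chi_Q:E\to[0,1]$ be $2^l$-Lipschitz, equal to $1$ on $B_{4\cdot2^{-l}}(q)$ and to $0$ outside $B_{5\cdot2^{-l}}(q)$. Define
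\[
F_l:=F_{l-1}+\sum_Q\chi_Q(F_Q'-F_{l-1}).
\]
On $D_Q$ we have
\begin{equation}\label{onestep}
|F_l-F_{l-1}|\le C\eta(Q)L_Q2^{-l},\qquad \Lip(F_l|D_Q)\le(1+C\eta(Q))L_Q.
\end{equation}

For $x\in E$ let $L_l(x):=\max\{1,\Lip(F_l|B_{20\cdot2^{-l}}(x))\}$. If $\chi_Q$ does not vanish identically on this ball, then $|x-q|<25\cdot2^{-l}$. Hence $\eta(Q)\le\tilde p_l(x)$ and $L_Q\le L_{l-1}(x)$. Take two points of the ball. If their distance is at least $2^{-l}$, use the first bound in (\ref{onestep}). Otherwise, either both lie in one such $D_Q$, or $F_l=F_{l-1}$ at both. In all cases we get
\[
L_l(x)\le(1+C\tilde p_l(x))L_{l-1}(x).
\]
Thus $L_l(x)\le e^{C\delta_0}\le2$ when $\delta_0$ is small, and (\ref{onestep}) yields
\begin{equation}\label{tail}
|F_I-F_j|\le C\delta_02^{-j},\quad 0\le j\le I.
\end{equation}
For a pair with $2^{-j-1}<|x-y|\le2^{-j}$, combine (\ref{tail}) with $L_j(x)\le2$. This shows that $F_I$ is $3$-Lipschitz when $\delta_0$ is small.

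Let $F$ be the map whose components are the maps $F_I$, for all colors and all $\omega,\nu$, and the linear functions $\langle w,\cdot\rangle$ for $w\in W_0(q)$, $q\in N_0$. Its Lipschitz constant and the dimension of its target are at most $C$.

\textbf{Step 3} The secants turn little during a delay.

Fix $x\in E$ with branch $(Q_l)$. We claim that, for $0\le i<t\le I+1$,
\begin{equation}\label{delay}
\tau(Q_l)\ge t\ \text{ for all }l\in[i,t)\quad\Longrightarrow\quad\sum_{k=i}^{t-1}p_k(x)^{1/4}\le C\delta_0^{1/8}.
\end{equation}
For $k\in[i,t)$ take $l:=k+\lfloor(t-k)/20\rfloor$. Since $\tau(Q_l)\ge t$, we have $\eta(Q_l)\le2\cdot2^{-(t-l)/8}$. Let $x'$ be a point where the minimum defining $\eta(Q_l)$ is attained. Then $|x-x'|\le27\cdot2^{-l}$ and $p_k(x')\le2^{l-k}\eta(Q_l)$. By $(b)$,
\[
p_k(x)\le2^{l-k}\eta(Q_l)+27A\,2^{k-l}\le C\,2^{-(t-k)/20}.
\]
Together with $p_k\le\delta_0$, this gives $p_k(x)^{1/4}\le C\delta_0^{1/8}2^{-(t-k)/160}$, and (\ref{delay}) follows. We take $\delta_0$ so small that the bound in (\ref{delay}) is at most $1/(2A)$.

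\textbf{Step 4} The lower bound.

Let $y\in E$ satisfy $2^{-j-1}<|x-y|\le2^{-j}$, so that $0\le j\le I$. Let $t\le j$ be the last level, up to $j$, at which a completion occurs on the branch of $x$. Put $t=0$ if there is none. The sequence $\tau(\pi(Q_l))$ is non-increasing for $t\le l\le j$. By (\ref{sched}), $\tau(Q_l)\ge j+1$ for these $l$, and so
\begin{equation}\label{second}
\sum_{k=t}^jp_k(x)^{1/4}\le\frac1{2A}.
\end{equation}
If $t=0$, then by $(c)$ one of the linear components gives $|F(x)-F(y)|\ge|x-y|/2$.

Suppose that $t>0$, and write $\pi(Q_{t-1})=Q_i$. Then $\tau(Q_i)=t$, and
\begin{equation}\label{protected}
\pi(Q_l)=Q_i\ \text{ for }i\le l<t,\qquad \kappa(Q_l)=Q_i\ \text{ for }t\le l\le j.
\end{equation}
By (\ref{sched}), $\tau(Q_l)\ge t$ for $i\le l<t$. Hence (\ref{delay}), (\ref{second}) and $(c)$ provide $w\in W_i(q_i)$ with $|\langle w,x-y\rangle|\ge|x-y|/2$.

Consider the sequence $(F_l)$ determined by the color of $Q_i$, the index $\omega$ of $w$, and an index $\nu$ such that $x$ lies in the $\nu$-th member of the cover of $D_{Q_i}$. We have $\chi_{Q_i}(x)=\chi_{Q_i}(y)=1$ and $|x-y|\le2^{-t}\le\eta(Q_i)^82^{-i}$. Thus (\ref{detect}) gives
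\[
|F_i(x)-F_i(y)|\ge\Big(\frac16-C\delta_0\Big)|x-y|.
\]
Let $Q=(q,l)$ be an active node with $i<l\le j$ such that $B_{5\cdot2^{-l}}(q)$ contains $x$ or $y$. Then $|q-q_l|\le8\cdot2^{-l}$. By (\ref{protected}) and the coloring rule, $Q$ and $Q_i$ have different colors. Therefore $F_j=F_i$ at $x$ and at $y$. Finally, (\ref{tail}) gives $|F_I(x)-F_I(y)|\ge|x-y|/7$ when $\delta_0$ is small.
\end{proof}

\section{Sets with almost constant volume ratio}\label{sec4}

We return to a non-collapsed RCD$(-1,n)$ space $(X,\sd,\Hn)$. The goal of this section is the following proposition.

\begin{prop}\label{pinched}
There exist $\delta\in(0,1)$, $m_1$ and $L_1$, depending only on $n$, with the following property. Let $0<R\le1$, $a\in\R$, and let $E\subset X$ be a finite set with $\diam E\le\delta R$. Assume that
\[
u(x,\sd(x,y))\ge a\quad\text{and}\quad u(x,R)\le a+\delta
\]
for all distinct $x,y\in E$. Then $E$ admits a bi-Lipschitz embedding into $\R^{m_1}$ with distortion at most $L_1$.
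\end{prop}

\subsection{Secants of the distance map}

For $x\ne y$ define
\[
\sigma_{x,y}(z):=\frac{\sd(x,z)-\sd(y,z)}{\sd(x,y)}\in[-1,1].
\]
The triangle inequality shows that
\begin{equation}\label{siglip}
\sup_X|\sigma_{x,y}-\sigma_{x',y'}|\le2\,\frac{\sd(x,x')+\sd(y,y')}{\sd(x,y)}.
\end{equation}
Part (1) of the next lemma is the argument of \cite[Section 2]{CN13}. Part (2) says that $\sigma_{x,y}$ is almost determined by its values near $x$.

\begin{lem}\label{secant}
Let $r:=\sd(x,y)>0$ and $R\le1$.
\begin{enumerate}
\item[$(1)$] If $2r\le R$, then $\mu_{x,R}(\{\sigma_{x,y}\ge1/2\})\ge c-2\big(u(x,R)-u(x,2r)\big)$.
\item[$(2)$] If $r\le s\le R$, then
\[
\int\big|\sigma_{x,y}-\sigma_{x,y}\circ\Gamma_x^{s/R}\big|\dd\mu_{x,R}\le C\Big(u(x,R)-u(x,s)+\frac rs\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $\sigma=\sigma_{x,y}$. For $z'=\Gamma_x^t(z)$ we have $\sd(x,z)=\sd(x,z')+\sd(z',z)$ and $\sd(y,z)\le\sd(y,z')+\sd(z',z)$. This and the symmetric statement give
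\begin{equation}\label{sandwich}
\sigma\circ\Gamma_x^t\le\sigma\le\sigma\circ\Gamma_y^t\quad\Hn\text{-a.e.}
\end{equation}
We have $\sigma\ge1/2$ on $B_{r/4}(y)$, and $\mu_{x,2r}(B_{r/4}(y))\ge c$. So (1) follows from (\ref{sandwich}) with $t=2r/R$ and Lemma \ref{volume}(2).

By (\ref{sandwich}), the integral in (2) is at most $\int(\sigma\circ\Gamma_y^{s/R}-\sigma\circ\Gamma_x^{s/R})\dd\mu_{x,R}$. By Lemma \ref{volume}(2) and (3), the images of $\mu_{x,R}$ under $\Gamma_y^{s/R}$ and $\Gamma_x^{s/R}$ are both within $C(u(x,R)-u(x,s)+r/s)$ of $\mu_{x,s}$ in total variation. This proves (2).
\end{proof}

\subsection{A quantitative cone estimate}

The proof of the following lemma uses the method of Cheeger-Colding \cite{ChCo96}. We give the details because the power rate is needed.

\begin{lem}\label{cone}
Let $0<r\le1/8$ and $p:=u(x,8r)-u(x,r)$. Then
\[
\iint\Big|4\,\sd\big(\Gamma_x^{1/2}(y),\Gamma_x^{1/2}(z)\big)^2-\sd(y,z)^2\Big|\dd\mu_{x,r}(y)\dd\mu_{x,r}(z)\le Cr^2p^{1/4}.
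\]
\end{lem}

\begin{proof}
We may assume $p\le1$. Replace $\sd$ by $\sd/r$, write $B_s=B_s(x)$ and $b=b_x$, and let $\mm$ be the multiple of $\Hn$ with $\mm(B_1)=1$. The space is now RCD$(K,n)$ with $K=-r^2$. By Lemma \ref{volume}(1), $|K|\le\min\{p,1/64\}$, and
\begin{equation}\label{volpinch}
|\mm(B_s)-s^n|\le Cp,\quad\forall s\in[1,8].
\end{equation}

\textbf{Step 1} The Laplacian of $b$.

Fix a smooth function $\zeta\ge0$ which equals $1$ on $[0,6]$ and $0$ on $[7,\infty)$. Then
\[
\int\zeta(\sd(x,\cdot))\dd(n\mm-\mathbf{\Delta}b)=-\int_6^7\big(n\zeta(s)+s\zeta'(s)\big)'\,\mm(B_s)\dd s.
\]
The right side vanishes if $\mm(B_s)$ is replaced by $s^n$, so it is at most $Cp$ by (\ref{volpinch}). In view of (F1), this gives
\begin{equation}\label{lap}
|\mathbf{\Delta}b-n\mm|(B_6)\le Cp.
\end{equation}

\textbf{Step 2} A regularization of $b$.

Fix $\Psi\in C_c^\infty(\R)$ with $\Psi(s)=s$ on $[0,8]$ and $\Psi=0$ on $[12,\infty)$. Put $\bar b:=\Psi(b)$ and $h:=n\Psi'(b)+2b\Psi''(b)$. Since $|\nabla b|^2=2b$, the chain rule gives
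\[
\mathbf{\Delta}\bar b-h\mm=\Psi'(b)(\mathbf{\Delta}b-n\mm).
\]
Let $\mathrm{h}_t$ be the heat flow, and define
\[
f:=\int_0^\infty e^{-t}\,\mathrm{h}_t(\bar b-h)\dd t,\qquad e_0:=f-\bar b.
\]
By the Bakry-\'Emery estimate \cite{AGS14}, $\mathrm{h}_t$ increases Lipschitz constants by a factor at most $e^{|K|t}$. Thus $|f|+|\nabla f|\le C$. Since $\Delta f=h+e_0$, $f$ is a test function. Integration by parts and (\ref{lap}) give
\begin{equation}\label{energy}
\int(|\nabla e_0|^2+e_0^2)\dd\mm=\int e_0\dd(\mathbf{\Delta}\bar b-h\mm)\le Cp.
\end{equation}

On $B_4$ we have $f=b+e_0$ and $\Delta f=n+e_0$. Take $\varphi$ as in (F3). By (F2), (\ref{energy}) and (\ref{lap}),
\[
\int\varphi|\Hess f|_{\mathsf{HS}}^2\dd\mm\le\int b\,\Delta\varphi\dd\mm+Cp^{1/2}\le n\int\varphi\dd\mm+Cp^{1/2}.
\]
The function $\mathcal{E}:=|\Hess f-g|_{\mathsf{HS}}$ satisfies $\mathcal{E}^2=|\Hess f|_{\mathsf{HS}}^2-n-2e_0$ on $B_4$. Hence
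\begin{equation}\label{hess}
\int_{B_2}\mathcal{E}\dd\mm\le Cp^{1/4}.
\end{equation}

\textbf{Step 3} Taylor's formula along geodesics.

Set
\[
T_1(y,z):=f(y)-f(z)+\langle\nabla f,\nabla b_y\rangle(z)-b_y(z).
\]
Fix $y\in B_1$ and a Borel set $U\subset B_1$ of positive measure, and apply (F4) with center $y$. Since $I'$ is bounded, $I(0)-I(1)+I'(1)=\int_0^1tI''(t)\dd t$. Moreover $\int|\nabla b_y|^2\dd\mu_t=2t^2\int b_y\dd\mu_1$. Therefore
\[
\int T_1(y,\cdot)\dd\mu_1=\int_0^1\frac1t\int(\Hess f-g)(\nabla b_y,\nabla b_y)\dd\mu_t\dd t.
\]
Here $|\nabla b_y|\le2t$ holds $\mu_t$-a.e. Taking for $U$ the sets where $T_1(y,\cdot)$ is positive and negative, we find
\[
\int_{B_1}|T_1(y,z)|\dd\mm(z)\le4\int_0^1\int_{B_1}\mathcal{E}(\Gamma_y^t(z))\dd\mm(z)\dd t.
\]
Integrate over $y\in B_1$, noting that $\Gamma_y^t(z)\in B_2$. For $t\ge1/2$ use (\ref{mcp}) in the variable $z$. For $t\le1/2$ use $\Gamma_y^t(z)=\Gamma_z^{1-t}(y)$ and (\ref{mcp}) in the variable $y$. By (\ref{hess}), the norm of $T_1$ in $L^1(B_1\times B_1)$ is at most $Cp^{1/4}$.

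Now add $T_1(y,z)$ and $T_1(z,y)$, and replace $\nabla f$ by $\nabla b$ using (\ref{energy}). We obtain
\begin{equation}\label{T}
\begin{gathered}
\int_{B_1\times B_1}|T|\dd(\mm\otimes\mm)\le Cp^{1/4},\quad\text{where}\\
T(y,z):=\langle\nabla b,\nabla b_y\rangle(z)+\langle\nabla b,\nabla b_z\rangle(y)-\sd(y,z)^2.
\end{gathered}
\end{equation}

\textbf{Step 4} Conclusion.

Apply the first formula of (F4) on $X\times X$, with center $(x,x)$, to the function $\sd(y,z)^2/2$ and a Borel set $U\subset B_1\times B_1$. By (F5),
\[
\big(t^{-2}I(t)\big)'=t^{-3}\int T\dd\mu_t.
\]
For $t\in[1/2,1]$, (\ref{mcp}) shows that $(\mm\otimes\mm)(U)\,\mu_t\le C\,(\mm\otimes\mm)\llcorner(B_1\times B_1)$. Integrate over these $t$ and use (\ref{T}). Taking for $U$ the sets where the expression inside the absolute value in the statement is positive and negative finishes the proof.
\end{proof}

\subsection{Slow turning of the secants}

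\begin{proof}[Proof of Proposition \ref{pinched}]
We may assume that $E$ has at least two points. We choose constants in the order $c_0,\beta,\Lambda,c_1,\alpha,A,\delta$. Each depends only on $n$, and the constants $C$ in the estimates do not depend on $\beta$, $\alpha$ or $\delta$.

\textbf{Step 1} The embedding into $L^2$.

Fix $x_0\in E$ and put $\mu:=\mu_{x_0,R}$. By Lemma \ref{volume}(3),
\begin{equation}\label{mu}
\|\mu-\mu_{x,R}\|\le C\delta,\quad\forall x\in E.
\end{equation}
Define $\Phi:E\to L^2(\mu)$ by $\Phi(x):=\sd(x,\cdot)/(\delta R)$. Then
\[
\Phi(x)-\Phi(y)=\frac{\sd(x,y)}{\delta R}\,\sigma_{x,y}.
\]
When $\delta$ is small, Lemma \ref{secant}(1) and (\ref{mu}) give $c_0\le\|\sigma_{x,y}\|_{L^2(\mu)}\le1$ for distinct $x,y\in E$. Thus $\Phi$ has distortion at most $1/c_0$, and $\diam\Phi(E)\le1$. It suffices to check the hypotheses of Theorem \ref{reduction} for $\Phi(E)$. Condition $(a)$ follows from the Bishop-Gromov inequality.

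\textbf{Step 2} The functions $p_k$ and the sets $W_i(q)$.

Let $\beta\in(0,1/2)$ be a small constant, to be fixed below. Put
\[
\Lambda:=\frac1{c_0\beta},\qquad r_k:=2^{-k}\delta R,\qquad s_k:=\Lambda r_k.
\]
We require $8\Lambda\delta\le1$, so that $8s_0\le R$. With $\bar u:=\max\{u,a\}$, define
\[
p_k(x):=\bar u(x,8s_k)-\bar u(x,s_k),\quad x\in E,\ k\ge0.
\]
Then $0\le p_k\le\delta$ and $\sum_kp_k\le3\delta$. Moreover $|p_k(x)-p_k(y)|\le C\sd(x,y)/s_k$. This follows from Lemma \ref{volume}(3) if $\sd(x,y)\le s_k$, and is trivial otherwise. So $(b)$ holds once $A$ is large and $3\delta\le\delta_0(n,A)$.

For $q\in E$ and $i\ge0$, consider the functions $\sigma_{x',y'}$ with $x',y'\in B_{5r_i/c_0}(q)\subset X$ and $\sd(x',y')\ge r_i/4$. By (\ref{siglip}) and the Bishop-Gromov inequality, at most $C(n,\beta)$ of them form a $\beta$-dense subset of this family in the supremum norm. Let $W_i(q)$ consist of the $L^2(\mu)$-normalizations of those which are non-zero in $L^2(\mu)$.

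\textbf{Step 3} Verification of $(c)$.

Let $x,y,q\in E$ and $0\le i\le j$ be such that their images under $\Phi$ satisfy the distance conditions in $(c)$. Then
\[
\sd(x,q)\le2r_i/c_0,\qquad r_j/2<\sd(x,y)\le r_j/c_0=\beta s_j.
\]
Assume that $\sum_{k=i}^jp_k(x)^{1/4}\le\alpha$. For $k\le j$ we have $s_k\ge\sd(x,y)$, and hence
\[
p_k(x)=u(x,8s_k)-u(x,s_k),\qquad u(x,R)-u(x,s_k)\le\delta.
\]

For $z,z'\in B_R(x)$ write
\[
z_k:=\Gamma_x^{s_k/R}(z),\qquad d_k(z,z'):=\sd(z_k,z_k')/s_k.
\]
For $k\le j$, the law of $z_k$ under $\mu_{x,R}$ is at most $e^\delta\mu_{x,s_k}$, and $z_{k+1}=\Gamma_x^{1/2}(z_k)$ almost everywhere. Lemma \ref{cone} gives
\[
\iint|d_{k+1}^2-d_k^2|\dd\mu_{x,R}\dd\mu_{x,R}\le Cp_k(x)^{1/4}.
\]
Summing over $i\le k<j$ and using $|d_j-d_i|^2\le|d_j^2-d_i^2|$, we get
\begin{equation}\label{drift}
\iint|d_j-d_i|\dd\mu_{x,R}\dd\mu_{x,R}\le C\alpha^{1/2}.
\end{equation}

The ball $B_{\beta\sd(x,y)}(y)$ lies in $B_{s_j}(x)$ and has radius at least $\beta s_j/(2\Lambda)$. So its $\mu_{x,s_j}$-measure is at least $2c_1$ for some $c_1=c_1(n,\beta)>0$. If $2\delta\le c_1$, then by Lemma \ref{volume}(2) the set of $z'$ for which $z_j'$ lies in this ball has $\mu_{x,R}$-measure at least $c_1$. By (\ref{drift}) we can fix such a $z'$ with
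\begin{equation}\label{goodray}
\int|d_j(z,z')-d_i(z,z')|\dd\mu_{x,R}(z)\le C\alpha^{1/2}/c_1.
\end{equation}
The number
\[
\lambda:=\frac{\sd(x,z')}R=\frac{\sd(x,z_j')}{s_j}=\frac{\sd(x,z_i')}{s_i}
\]
lies in $[1/(4\Lambda),2\beta]$. For $k\in\{i,j\}$ we have the identity
\[
\sigma_{x,z_k'}(z_k)=\frac1\lambda\Big(\frac{\sd(x,z)}R-d_k(z,z')\Big).
\]
By Lemma \ref{secant}(2), the left side differs from $\sigma_{x,z_k'}(z)$ by at most $C(\delta+\beta)$ in $L^1(\mu_{x,R})$. By (\ref{siglip}), $|\sigma_{x,y}-\sigma_{x,z_j'}|\le2\beta$. Combining these facts with (\ref{goodray}) and (\ref{mu}), we obtain
\[
\|\sigma_{x,y}-\sigma_{x,z_i'}\|_{L^1(\mu)}\le C\big(\beta+\delta+\Lambda\alpha^{1/2}/c_1\big)\le C\beta,
\]
where we have chosen $\alpha:=(\beta c_1/\Lambda)^2$ and $\delta\le\beta$.

Since $r_i/4\le\sd(x,z_i')\le2r_i/c_0$, the function $\sigma_{x,z_i'}$ belongs to the family of Step 2. All these functions are bounded by $1$. Hence some member $\sigma$ of the $\beta$-dense subset satisfies $\|\sigma_{x,y}-\sigma\|_{L^2(\mu)}\le C\beta^{1/2}$. Fix $\beta$ so that this bound is at most $c_0/2$. Then $\sigma\ne0$, and the angle between $\sigma$ and $\Phi(x)-\Phi(y)$ is at most $\pi/6$. Thus $(c)$ holds for $A\ge1/\alpha$.

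None of the lower bounds required of $A$ depends on $\delta$. We fix $A$, and then take $\delta$ small enough to meet all the conditions above.
\end{proof}

\section{The embedding into Euclidean space}\label{sec5}

In this section $S$ is a finite subset of $X$, all balls are intersected with $S$, and $t_l:=2^{-l}$. At each point, Proposition \ref{pinched} will take care of all but a bounded number of scales. The following lemma treats the remaining scales, in a dimension independent of their number.

\begin{lem}\label{few}
Let $\epsilon\in(0,1)$ and $L\ge1$, and let $\rho_1,\dots,\rho_N:S\to[0,1]$ be $1$-Lipschitz. There is a $C(n,\epsilon,L,N)$-Lipschitz map $G:S\to\R^{m_2}$, with $m_2=m_2(n,\epsilon)$, such that $|G(x)-G(y)|\ge\sd(x,y)$ whenever
\[
\sd(x,y)<1\quad\text{and}\quad\epsilon\,\sd(x,y)\le\rho_k(x)\le L\,\sd(x,y)\ \text{ for some }k.
\]
\end{lem}

\begin{proof}
For $l\ge1$ let $Z_l$ be a maximal $\epsilon t_l/8$-separated subset of
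\[
\{x\in S:\epsilon t_l\le\rho_k(x)\le2Lt_l\ \text{for some }k\}.
\]
We regard points of different $Z_l$ as different. For $z\in Z_l$ put $\varphi_z:=(\epsilon t_l/4-\sd(z,\cdot))_+$. Split each $Z_l$ into $C(n,\epsilon)$ numbered classes which are $20t_l$-separated. Let $J=J(\epsilon)$ be a large integer with $2^J\ge20/\epsilon$. The \textit{color} of $z\in Z_l$ consists of the number of its class and the residue of $l$ modulo $J$.

The map $G$ has one real component for each color. Fix a color, and let $l$ run through the corresponding residue class. Set $G_l=0$ for $l\le0$, and for $l\ge1$ define
\[
G_l:=G_{l-J}+\sum_zw_z\varphi_z,\qquad w_z:=\frac{100}\epsilon\max\{1,\Lip(G_{l-J}|B_{4t_l}(z))\}.
\]
The sum is over the points of $Z_l$ with this color. As $Z_l$ is empty for large $l$, the sequence is eventually constant. Its limit $G_\infty$ is the component of $G$.

Let $L_l(x):=\max\{1,\Lip(G_l|B_{\epsilon t_l/4}(x))\}$. At most one $\varphi_z$ in the sum is non-zero somewhere on this ball. If there is none, then $L_l(x)\le L_{l-J}(x)$. If there is one, then $B_{4t_l}(z)\subset B_{\epsilon t_{l-J}/4}(x)$, so
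\begin{equation}\label{growth}
w_z\le\frac{100}\epsilon L_{l-J}(x),\qquad L_l(x)\le\frac{101}\epsilon L_{l-J}(x).
\end{equation}
In this second case $\epsilon t_l/2\le\rho_k(x)\le3Lt_l$ for some $k$. For a given $x$, this happens for at most $T:=N(1+\log_2(6L/\epsilon))$ values of $l$. Hence $w_z\le(101/\epsilon)^{T+1}$ for all $z$, and at most $T$ of the functions $\varphi_z$ of this color are non-zero at any point. This proves the Lipschitz bound.

Let $x\ne y$ be as in the statement, and choose $l\ge1$ with $t_l\le\sd(x,y)<2t_l$. There is $z\in Z_l$ with $\sd(x,z)<\epsilon t_l/8$. Use the color of $z$. All terms added at level $l$ vanish at $y$, so
\[
|G_l(x)-G_l(y)|\ge w_z\frac{\epsilon t_l}8-\frac{\epsilon w_z}{100}\,2t_l\ge\frac{\epsilon w_zt_l}{10}.
\]
Moreover $L_l(x),L_l(y)\le2w_z$. By (\ref{growth}), at $x$ and at $y$ we have
\[
|G_\infty-G_l|\le50w_zt_l\sum_{i\ge1}\Big(\frac{101}\epsilon\Big)^{i-1}2^{-iJ}\le\frac{\epsilon w_zt_l}{40},
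\]
provided that $J(\epsilon)$ is large. Thus $|G_\infty(x)-G_\infty(y)|\ge\epsilon w_zt_l/20\ge5t_l\ge\sd(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By rescaling and the Bishop-Gromov inequality, we may assume $K=-1$. It suffices to embed every finite set $S\subset B_D(o)$ with uniform bounds. Indeed, take finite sets containing $o$ which increase to a dense set, and embeddings which satisfy (\ref{bilip}) and vanish at $o$. A diagonal subsequence converges on the dense set, and the limit extends by continuity.

Let $\delta$ be as in Proposition \ref{pinched}. By the Bishop-Gromov inequality, there is an integer $N=N(n,D,v)$ with $u(x,1)<N\delta$ for all $x\in B_D(o)$. For $0\le k\le N$ and $x\in S$ define
\[
\ell_k(x):=\inf\big(\{s\in(0,1]:u(x,s)\ge k\delta\}\cup\{1\}\big),\qquad
\rho_k(x):=\min_{x'\in S}\big(\ell_k(x')+\sd(x,x')\big).
\]
The functions $\rho_k$ are $1$-Lipschitz, $\rho_k\le\ell_k$, and $0=\rho_0\le\rho_1\le\cdots\le\rho_N=1$.

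\textbf{Step 1} A map for each value of the volume ratio.

Let $\theta\in(0,\delta/12]$, to be chosen in Step 2, and fix $k<N$. For $l\ge0$, take a maximal $\theta t_l$-separated subset of $\{t_l\le\rho_{k+1}<2t_l\}$. Call its points \textit{centers}, and put $r_z:=\theta t_l$ for each of them. On $B_{3r_z}(z)$ we have $t_l/2<\rho_{k+1}<4t_l$. Using the residue of $l$ modulo $3$ and a splitting into $6r_z$-separated classes, color the centers so that the balls $B_{3r_z}(z)$ of each color are disjoint. The number of colors depends only on $n$.

Fix a center $z$, and go through the points of $B_{3r_z}(z)$ in order of increasing $\ell_k$. Keep a point $x$ if its distance from every point already kept exceeds $\ell_k(x)$. Let $E_z$ be the set of kept points. Then every $x\in B_{3r_z}(z)$ is within $\ell_k(x)$ of $E_z$.

Distinct $x,y\in E_z$ satisfy $\sd(x,y)>\ell_k(x)$, so $u(x,\sd(x,y))\ge k\delta$. For $R:=t_l/2$ we have $R<\ell_{k+1}(x)$, so $u(x,R)<(k+1)\delta$. Also $\diam E_z\le6\theta t_l\le\delta R$. Proposition \ref{pinched} and McShane's theorem give a $C_1$-Lipschitz map $f_z:S\to\R^{m_1}$, with $C_1=C_1(n)$ and $f_z(z)=0$, which does not decrease distances on $E_z$.

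Let $\chi_z:S\to[0,1]$ be $r_z^{-1}$-Lipschitz, equal to $1$ on $B_{2r_z}(z)$ and to $0$ outside $B_{3r_z}(z)$. Let $F_k$ be the map which has one component $\sum_z\chi_zf_z$ for each color. All the $F_k$ take values in one Euclidean space, whose dimension depends only on $n$. For some $C_2=C_2(n)\ge1$,
\begin{equation}\label{Fk}
\Lip(F_k|S)\le C_2,\qquad |F_k|\le C_2\theta\rho_{k+1}.
\end{equation}

Put $\epsilon:=1/(4+4C_1)$. We claim that, for $r=\sd(x,y)>0$,
\begin{equation}\label{Fklow}
\max\{\rho_k(x),\rho_k(y)\}\le\epsilon r,\quad\rho_{k+1}(x)>\frac{2r}\theta
\quad\Longrightarrow\quad|F_k(x)-F_k(y)|\ge\frac r2.
\end{equation}
Indeed, choose $l$ with $t_l\le\rho_{k+1}(x)<2t_l$, and a center $z$ for this $l$ with $\sd(x,z)<r_z$. Then $r<r_z$, so $\chi_z(x)=\chi_z(y)=1$. There is $x'\in S$ with $\ell_k(x')+\sd(x,x')\le\epsilon r$. It lies in $B_{3r_z}(z)$, so $x$ is within $\epsilon r$ of $E_z$. The same holds for $y$. Therefore $|f_z(x)-f_z(y)|\ge(1-2\epsilon-2C_1\epsilon)r=r/2$.

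\textbf{Step 2} Adding the maps.

Set
\[
M:=1+8C_2,\qquad\theta:=\min\Big\{\frac\delta{12},\frac{M^{-N}}{32C_2}\Big\},\qquad F:=\sum_{k=0}^{N-1}M^{-k}F_k.
\]
Let $G$ be given by Lemma \ref{few} for $\rho_1,\dots,\rho_N$, the above $\epsilon$, and $L=2/\theta$. The dimension of its target depends only on $n$, because $\epsilon$ does.

Let $0<r=\sd(x,y)<1$, and let $k$ be the largest index with $\max\{\rho_k(x),\rho_k(y)\}\le\epsilon r$. Then $k<N$. Exchanging $x$ and $y$ if necessary, we have $\rho_{k+1}(x)>\epsilon r$. If $\rho_{k+1}(x)\le2r/\theta$, then $|G(x)-G(y)|\ge r$.

Otherwise (\ref{Fklow}) applies. Use the first bound in (\ref{Fk}) for the indices $k'>k$. For $k'<k$ use the second bound, together with $\rho_{k'+1}\le\rho_k\le r$ at $x$ and $y$. This gives
\[
|F(x)-F(y)|\ge M^{-k}\frac r2-C_2r\sum_{k'>k}M^{-k'}-2C_2\theta r\sum_{k'<k}M^{-k'}\ge M^{-N}\frac r4.
\]

\textbf{Step 3} Distant pairs.

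Let $z_1,\dots,z_{N'}$ be a maximal $1/4$-separated subset of $S$, so that $N'\le C(n,D)$. Put $\varphi_i:=(1/2-\sd(z_i,\cdot))_+$. At most $m_3=m_3(n)$ of these functions are non-zero at any point. Define
\[
G':=\sum_{i=1}^{N'}\varphi_i\cdot(1,i,i^2,\dots,i^{2m_3-1}).
\]
If $\sd(x,y)\ge1$, then $\varphi_i(x)\ge1/4$ and $\varphi_i(y)=0$ for some $i$. Any $2m_3$ of the vectors in the sum are linearly independent, by the Vandermonde determinant. Hence $|G'(x)-G'(y)|\ge c(n,D)$, while $\sd(x,y)\le2D$.

The map $(F,G,G')$ therefore has distortion at most $C(n,D,v)$, and the dimension of its target depends only on $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), take $D>\diam X$. For (2), apply Theorem \ref{main} to the unit ball about $o$ in $(X,\sd/R)$. This embeds $B_R(o)$ with distortion $C(n,v)$, independently of $R$. Let $R\to\infty$, and use the diagonal argument from the beginning of the preceding proof.
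\end{proof}

\section{Examples}

We close with three examples which locate Theorem \ref{main} among the results recalled in the introduction.

\begin{exmp}\label{ex1}
The embedding cannot in general be built from eigenfunctions. The cube $[0,\pi]^n$ is a non-collapsed RCD$(0,n)$ space. Its eigenspaces are spanned by the products $\prod_i\cos(k_ix_i)$, whose differentials vanish at the origin. So no eigenmap and no heat kernel mapping of the cube is bi-Lipschitz. For the interval this is observed in \cite{HS21}.
\end{exmp}

\begin{exmp}
Let $n\ge3$, and let $Z$ be a closed connected $(n-1)$-manifold with $\mathrm{Ric}\ge n-2$. The Euclidean cone over $Z$ is a non-collapsed RCD$(0,n)$ space \cite{K15}. By Corollary \ref{cor}, it embeds into $\R^{m(n)}$ with distortion depending only on $n$ and $\mathrm{vol}(Z)$. If $Z$ is not a homology sphere, the vertex has no Euclidean chart. If some sectional curvature of $Z$ is less than $1$, the cone is not an Alexandrov space.
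\end{exmp}

\begin{exmp}
For $K<0$ the distortion in Theorem \ref{main} must depend on $D$. Otherwise the diagonal argument would give a bi-Lipschitz embedding of hyperbolic space into $\R^m$. This is impossible, since hyperbolic space is not doubling.
\end{exmp}

\end{document}
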